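\documentclass[reqno]{amsart}
\usepackage[a4paper, left=3cm, textwidth=15cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}
\title[Infinitely many minimal two-spheres]{Infinitely many minimal two-spheres for generic metrics}
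\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By approximating the Dirichlet energy, Sacks and Uhlenbeck found one minimal two-sphere in every closed Riemannian manifold with finite fundamental group. We show that in dimension at least five there are infinitely many, with pairwise disjoint images, if the metric is $C^\infty$-generic. No curvature assumption is made. The same holds for virtually torsion-free fundamental groups, unless the universal cover has the homotopy type of a wedge of two-spheres. The main step is to construct, with the Ginzburg--Landau approximation, critical values which lie just below a multiple of the area of a given sphere.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold, isometrically embedded in $\R^L$. The non-constant critical points of
\[
E(u)=\frac12\int_{S^2}|\nabla u|^2,\qquad u\in W^{1,2}(S^2,M),
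\]
are the branched minimal two-spheres of $M$. Sacks and Uhlenbeck \cite{SU} used their $\alpha$-energy to show that there is at least one if the universal cover $\tilde M$ is not contractible. This functional, the fourth order $\ep$-energy of Lamm \cite{La} and the Ginzburg--Landau energy all have a Morse theory, and one would like to know how many minimal spheres it yields. The rigidity theorems of Lamm, Malchiodi and Micallef \cite{LMM}, H\"orter, Lamm and Micallef \cite{HLM} and Gianocca \cite{Gi} show that the approximations can miss harmonic maps. For existence questions the opposite problem is more serious: all critical points of high energy might converge to bubble trees made of branched covers of the same few spheres.

Under curvature assumptions, Moore \cite{Mo90} and Moore and Ream \cite{MR} obtained finite lower bounds for the number of minimal spheres. For $M=S^3$, Wang and Zhou \cite{WZ} found four embedded ones for bumpy metrics; see \cite{four} for arbitrary metrics. If the genus is not prescribed, generic metrics have infinitely many minimal surfaces, by Irie, Marques and Neves \cite{IMN} in dimension three and by \cite{high} in higher dimensions. Our main result is the counterpart for two-spheres of Rademacher's theorem \cite{Ra} on closed geodesics.

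\begin{thm}\label{main}
Let $M$ be a closed manifold with $\dim M\geqslant5$ and finite fundamental group. For a residual set of $C^\infty$ metrics on $M$ there are infinitely many harmonic maps $S^2\to M$ whose images are pairwise disjoint embedded minimal spheres or projective planes.
\end{thm}

This is a special case of the next theorem, in which a point counts as a wedge of spheres.

\begin{thm}\label{general}
The conclusion of Theorem \ref{main} holds if $\dim M\geqslant 5$, $\pi_1(M)$ has a subgroup of finite index without elements of order two, and $\tilde M$ is not homotopy equivalent to a wedge of two-spheres.
\end{thm}

We call $A\colon S^2\to M$ a \emph{prime} if it is a conformal minimal embedding, or a conformal double cover of an embedded minimal projective plane with $A(-z)=A(z)$. Primes with the same image are counted once. Let $\Rat_d$ be the space of holomorphic maps $S^2\to S^2$ of degree $d$. For $\gamma\in\Rat_d$ the second variation of area of $A\circ\gamma$ has the form
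\[
Q(\nu)=\int_{S^2}\big(|\nabla^\perp\nu|^2-\langle V\nu,\nu\rangle\big),
\]
where the metric, the normal bundle and the potential $V$ are pulled back from the image of $A$. Let $\lambda(\gamma)$ be its lowest eigenvalue and put $\mu_d(A)=\inf_{\Rat_d}\lambda$. A metric is \emph{regular} if every minimal two-sphere is a branched cover of a prime, and the images of the primes are pairwise disjoint and carry no Jacobi fields. Finally, $\Sp(g)$ denotes the set of all finite sums of energies of harmonic two-spheres. Theorem \ref{general} follows from two results.

\begin{thm}\label{gap}
Let $A$ be a prime of energy $a$. Assume either that
\begin{itemize}
\item[(i)] $\mu_1(A)<0$ and $A$ has no normal Jacobi fields, or that
\item[(ii)] $\mu_1(A),\dots,\mu_{d-1}(A)>0>\mu_d(A)$ for some $d\geqslant2$.
\end{itemize}
Then for every $\delta>0$ there are an integer $\ell$ and a compact interval in $(\ell a-\delta,\ell a)$ which meets $\Sp(g')$ for all metrics $g'$ that are sufficiently $C^0$-close to $g$.
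\end{thm}

\begin{thm}\label{wedge}
Let $\dim M$ and $\pi_1(M)$ be as in Theorem \ref{general}. If a regular metric has only finitely many primes, and $\mu_d(A)>0$ for all of them and all $d$, then $\tilde M$ is homotopy equivalent to a wedge of two-spheres.
\end{thm}

If there are only finitely many primes, a small change of the metric makes their areas rational. Then $\Sp(g)$ has gaps of a fixed length, which Theorem \ref{gap} rules out. The assumption $\dim M\geqslant5$ serves to make generic metrics regular. We do not treat lower dimensions or non-generic metrics.

In section \ref{secGL} we prove a linking lemma for families of maps that are only continuous in $L^2$, so that bubbles may disappear at the boundary of the family. The idea of using the Ginzburg--Landau energy for such families is taken from Karpukhin and Stern \cite{KS}.

To prove Theorem \ref{gap} we attach many reflected copies of $A$ to an unstable cover of $A$ by small necks. Opening a neck saves energy, as in the catenoid estimate of Ketover, Marques and Neves \cite{KMN}. On the other hand, many necks together hold the unstable sheet in place, like the crushed ice of Rauch and Taylor \cite{RT}. Section \ref{secstar} contains the energy estimates. In case (i), treated in section \ref{secprime}, the necks are placed by means of a Coulomb energy. The closest earlier works are the doubling constructions of Kapouleas and McGrath \cite{KM} and of Chu and Stern \cite{CS}, where two sheets are joined to a surface of high genus in a three-manifold. The Coulomb point of view is due to \cite{CS}.

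Case (ii) needs a different argument, because the cover can move and a neck cannot be opened continuously at a branch point. In section \ref{seccover} we use a mod $2$ intersection argument with many bubbles, in the spirit of Bahri and Coron \cite{BC}. We group the necks so that none of them can reach a branch point unless a bubble disappears. The dual cycle is a classical one in configuration space \cite{Fu,Gr}. In section \ref{secwedge} we prove Theorem \ref{wedge} by a min-max argument which keeps away from the known spheres; compare Montezuma \cite{Mz} for hypersurfaces. The final section contains the proof of Theorem \ref{general}.

\section{The Ginzburg--Landau approximation}\label{secGL}
Let $F\colon\R^L\to[0,\infty)$ be smooth with $F^{-1}(0)=M$. We assume that its Hessian is positive in the directions normal to $M$, and that $F$ is a positive definite quadratic form outside a compact set. The functional
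\[
E_\ep(u)=\int_{S^2}e,\qquad e=\tfrac12|\nabla u|^2+\ep^{-2}F(u),
\]
on $W^{1,2}(S^2,\R^L)$ is coercive and semilinear, and it satisfies the Palais--Smale condition. For the following energy identity see Li \cite{Li}. We include a proof because we have to let $F$ vary.

\begin{prop}\label{identity}
Let $\ep_n\to0$ and let $u_n$ be critical points of $E_{\ep_n}$ of bounded energy. Then a subsequence converges to a bubble tree of harmonic spheres in $M$. The potential energy and the energy in the necks tend to zero. The same is true if $M$ and $F$ are transformed by a convergent sequence in $GL(L,\R)$.
\end{prop}

\begin{proof}
We drop the index $n$. By the maximum principle $|u|\leqslant C$, and hence $e\leqslant C\ep^{-2}$. Near $M$ we have $D^2F\geqslant-C\sqrt F$ and $|\nabla F|^2\geqslant cF$. As in \cite{ChS} this gives $\Delta e\geqslant-C(e+e^2)$, and therefore $\sup_{D_{r/2}}e\leqslant Cr^{-2}\int_{D_r}e$ on discs of small energy. Where $u$ is near $M$ we also get
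\begin{equation}\label{potential}
\Delta F(u)\geqslant c\ep^{-2}F(u)-C\ep^2e^2 .
\end{equation}
Now carry out the usual bubble tree construction. There is no bubble at a scale comparable to $\ep$, since a finite energy solution of $\Delta v=\nabla F(v)$ on $\R^2$ has $F(v)=0$ by the Pohozaev identity and is then constant. So all scales are much larger than $\ep$. Where the rescaled $e$ is bounded, \eqref{potential} gives $F(u)\leqslant C\ep^4$ for the rescaled $\ep$. There $\Delta u$ is bounded and $u$ converges in $C^1$ to a harmonic map.

Consider a neck, in a stereographic coordinate $z=\exp(t+i\theta)$, on which every dyadic annulus has energy at most $\delta$. Then $e\leqslant C\delta|z|^{-2}$, and \eqref{potential} gives $F(u)\leqslant C\delta(\ep/|z|)^4$. Hence the potential energy of the neck is at most $C\delta$, and $\ep^{-2}D^2F(u)\geqslant-C\sqrt\delta|z|^{-2}$. Differentiating the equation in $\theta$, we find that $I(t)=\int|u_\theta|^2d\theta$ satisfies $I''\geqslant(2-C\sqrt\delta)I$. Thus $\int I\,dt\leqslant C\delta$. With $\rho=4(1+r^2)^{-2}$ the Pohozaev identity on $D_r$ is
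\[
\int_{|z|=r}(|u_t|^2-|u_\theta|^2)\,d\theta=\frac{2}{\ep^{2}}\int_{|z|=r}r^2\rho F(u)\,d\theta-\frac2{\ep^{2}}\int_{D_r}(2\rho+|z|\rho')F(u)\,dx\,dy.
\]
The last integrand is non-negative for $r\leqslant1$. So the whole energy of the neck is at most $C\delta$, and $\delta$ can be taken arbitrarily small.
\end{proof}

If $u\in W^{1,2}(S^2,M)$ and $u^t$ solves the linear heat equation with $u^0=u$, then $\|u^t-u\|_2^2\leqslant CtE(u)$. Hence
\begin{equation}\label{heat}
E_\ep(u^t)\leqslant(1+C\ep)E(u)\qquad\text{for }0\leqslant t\leqslant\ep^3 .
\end{equation}
For $t>0$ the map $u\mapsto u^t$ is continuous from $L^2$ to $W^{1,2}$.

A \emph{barrier} consists of a compact manifold $\Lambda$, closed sets $\partial\CC\subset\CC\subset L^2(S^2,\R^L)\times\Lambda$, and a continuous section $\Theta$ of a vector bundle pulled back from $\Lambda$. We require that $\partial\CC$ contains all points of $\CC$ over $\partial\Lambda$, that $\Theta$ is defined on an open neighbourhood of $\CC\setminus\partial\CC$, and that its zero set is $\CC\setminus\partial\CC$. We put $E=\infty$ outside $W^{1,2}(S^2,M)$.

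A \emph{test family} is an $L^2$-continuous family $u_p\in W^{1,2}(S^2,M)$, where $p$ runs through a manifold $P$ without boundary and $\dim P+\dim\Lambda$ is the rank of the bundle. Its \emph{ends} are the $L^2$-limits of sequences $u_{p_i}$ for which $p_i$ leaves every compact set. Suppose that
\begin{equation}\label{link}
\sup_{\text{ends}}E<\alpha<\inf_{\CC}E,\qquad\sup_PE(u_p)<\beta<\inf_{\partial\CC}E .
\end{equation}
Then $(p,\theta)\mapsto\Theta(u_p,\theta)$ has a compact zero set, so its number of zeros mod $2$ is defined. We call it the \emph{intersection number}.

\begin{lemma}\label{linking}
If \eqref{link} holds and the intersection number is odd, then $\Sp(g')$ meets $[\alpha,\beta]$ for all $g'$ which are sufficiently $C^0$-close to $g$.
\end{lemma}

\begin{proof}
The inequalities \eqref{link} persist for $g'$. Define $E_\ep$ using an isometric embedding of $(M,g')$. To compare maps with the barrier, we compose them with a Lipschitz map between the two ambient spaces that extends the identity of $M$.

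Suppose that $\Sp(g')$ misses $[\alpha,\beta]$. By Proposition \ref{identity}, $E_\ep$ has no critical value in $[\alpha,\beta]$ for small $\ep$. We apply first the heat flow up to time $\ep^3$ and then the gradient flow of $E_\ep$ to the closure of the test family, which is compact in $L^2$. This gives an $L^2$-continuous homotopy which raises the energy by at most $C\ep$ and ends in $\{E_\ep\leqslant\alpha\}$.

A sequence with $\ep\to0$ and $E_\ep\leqslant b$ subconverges in $L^2$ to a map with $E\leqslant b$. Since $\CC$ and $\partial\CC$ are closed, it follows for small $\ep$ that the homotopy avoids $\partial\CC$, that the homotopy of the ends avoids $\CC$, and that the final maps avoid $\CC$. By homotopy invariance the intersection number is even.
\end{proof}

\section{Maps with many bubbles}\label{secstar}
Fix a prime $A$ with energy $a$ and image $K$. For $z\in S^2$ let $\zeta_z$ be a stereographic coordinate centred at $z$, scaled so that $A^*g=|d\zeta_z|^2$ at $z$, and let $D(z,\tau)=\{|\zeta_z|<\tau\}$. We write $\|\cdot\|$ for the $W^{1,2}$-norm. Constants $c,C>0$ do not depend on the number of discs unless this is stated.

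Let $U=A\circ\gamma$, with $\gamma$ in a compact subset of $\Rat_d$, and let $H$ be the second variation of $E$ at $U$. We split sections of $U^*TM$ as $v=\nu+\xi$, with $\nu$ normal and $\xi$ tangent to $K$. By Ejiri and Micallef \cite[Theorem 2.1]{EM}, $H(v)\geqslant Q(\nu)$, with equality if and only if $\xi$ solves a Cauchy--Riemann equation $\bar\partial\xi=L\nu$, where $L$ is a smooth bundle map. On $S^2$ this equation is always solvable. Let $v^0$ be the $L^2$-projection of $v$ to the holomorphic tangential fields, which form the tangent space of $A\circ\Rat_d$. G\aa rding's inequality and compactness give
\begin{equation}\label{coercive}
H(v)\geqslant c\|v\|^2-C\|v^0\|_2^2-C\|\nu\|_2^2 .
\end{equation}
The last term can be omitted if $\lambda(\gamma)$ has a positive lower bound.

Let $r$ be small. Consider at most $1/r$ discs $D_j=D(z_j,\tau_j)$ such that $\tau_j\leqslant r^5$ and the discs $D(z_j,r)$ are disjoint. Put $\Sigma=S^2\setminus\bigcup D_j$ and $T=\sum\tau_j^2$. Let $e_j$ be the value of $\frac12|\nabla U|^2$ at $z_j$ in the coordinate $\zeta_{z_j}$. Given $u\in W^{1,2}(\Sigma,M)$, extend $w=u-U$ harmonically to the discs, and let $v$ be the component of $w$ tangent to $M$ along $U$.

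\begin{lemma}\label{piece}
We have
\begin{equation}\label{garding}
E(u;\Sigma)-E(U)\geqslant c\|w\|^2-C\|w\|^2_{L^2(\Sigma)}-CT .
\end{equation}
Moreover, there is a section $\hat v$ of $U^*TM$ which equals $v$ outside the discs $D(z_j,r)$, has $\|\hat v\|\leqslant C\|w\|$, has the same mean as $v$ over $\partial D_j$ up to $C\tau_j\|w\|$, and satisfies
\[
E(u;\Sigma)-E(U)\geqslant-2\pi\sum e_j\tau_j^2+\tfrac12H(\hat v)-C(r^{1/4}+\|w\|)(\|w\|^2+T).
\]
\end{lemma}

\begin{proof}
Write $w^\perp=w-v$ and $\rho=|\zeta_{z_j}|$. Integration by parts gives
\[
E(u;\Sigma)=E(U;\Sigma)-\sum_j\int_{\partial D_j}\langle\partial_\rho U,v\rangle-\int_\Sigma\langle\Delta U,w^\perp\rangle+\frac12\int_\Sigma|\nabla w|^2 .
\]
By the divergence theorem on the discs the boundary terms are at most $C\sqrt T\|w\|$. This proves \eqref{garding}. On $\Sigma$ we have $w^\perp=\frac12\mathrm{II}_M(v,v)+O(|w|^3)$ and $|\nabla w^\perp|\leqslant C|w|(|\nabla w|+|w|)$. Hence, with $H_\Sigma$ the part of $H$ coming from $\Sigma$,
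\begin{equation}\label{expansion}
E(u;\Sigma)=E(U;\Sigma)-\sum_j\int_{\partial D_j}\langle\partial_\rho U,v\rangle+\frac12H_\Sigma(v)+\frac12\int_\Sigma|\nabla w^\perp|^2+O(\|w\|^3).
\end{equation}

On $D(z_j,r)$ we use a smooth orthonormal frame of $U^*TM$. These discs have total area at most $Cr$. So replacing the integrand of $H$ on them by the flat Dirichlet integrand costs at most $Cr^{1/4}\|w\|^2$. In the frame write $v=v_1+v_2+v_3$. Here $v_1(\rho)$ is the mean of $v$ over the circle of radius $\max(\rho,\tau_j)$, and $v_2$ is harmonic and equals $v-v_1$ on $\rho=r$. Put $\hat v=v_1+v_2$.

On $D_j$ we have $|\nabla v_2|\leqslant C\|w\|/r$. On the annulus $\tau_j<\rho<r$ the gradient of $v_1$ is orthogonal to those of $v_2$ and $v_3$, and Fourier expansion gives $\int_{\partial D_j}|v_3|^2\leqslant\tau_j\int|\nabla v_3|^2$. So the terms of \eqref{expansion} that contain $v_3$ are
\[
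\frac12\int|\nabla v_3|^2-\int_{\partial D_j}\langle\partial_\rho U+\partial_\rho v_2,v_3\rangle\geqslant-\pi\tau_j^2\big(\sqrt{e_j}+C\tau_j+C\|w\|/r\big)^2 .
\]
The boundary term of $\hat v$ is at most $C\tau_j^2(|\log\tau_j|^{1/2}+r^{-1})\|w\|$, the Dirichlet integral of $\hat v$ over $D_j$ is at most $C\tau_j^2r^{-2}\|w\|^2$, and $E(U;D_j)=\pi e_j\tau_j^2+O(\tau_j^3)$. Summing over $j$ proves the lemma.
\end{proof}

Let $\sigma_j$ be the inversion in $\partial D_j$. For $u\in L^2(S^2,\R^L)$ we call $u_0=u$ the \emph{centre} and $u_j=u\circ\sigma_j$ the \emph{leaves} of $u$. The index $\alpha$ runs over $0$ and the $j$. Assume that $u_0$ is $L^2$-close to our compact set of covers and that each $u_j$ is $L^2$-close to $A\circ SO(3)$. We denote the nearest points in $A\circ\Rat_d$ and in $A\circ PSL(2,\C)$ by $U_0=A\circ\gamma$ and $U_j=A\circ m_j$, and put
\[
\dd^2=\sum_\alpha\|u_\alpha-U_\alpha\|_2^2,\qquad E_*=\sum_\alpha E(U_\alpha)\in a\Z .
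\]
Let $o$ be the point of hyperbolic space $\HH^3\cong\R^3$ fixed by $SO(3)$. The condition $m_j\in SO(3)$ consists of the three equations $m_j^{-1}(o)=o$.

\begin{cor}\label{star}
Suppose that all $m_j$ lie in $SO(3)$, that $\dd$ is small and that $E(u)\leqslant E_*$. Let $w_\alpha$ and $\hat v_\alpha=\nu_\alpha+\xi_\alpha$ be given by Lemma \ref{piece}, and put $\varrho=r^{1/4}+\dd$. Then
\begin{align}
\sum\|w_\alpha\|^2+E_*-E(u)&\leqslant C(\dd^2+T),\label{s1}\\
E(u)-E_*&\geqslant-2\pi\sum_j\big(e_j(U_0)+e_j(U_j)\big)\tau_j^2+\frac12\sum H(\hat v_\alpha)-C\varrho(\dd^2+T),\label{s2}\\
\sum H(\hat v_\alpha)&\geqslant c\,\dd^2-CT-C\sum\|\nu_\alpha\|_2^2 .\label{s3}
\end{align}
In \eqref{s3} we may omit $\nu_\alpha$ if the lowest eigenvalue of $U_\alpha$ has a positive lower bound.
\end{cor}

\begin{proof}
We have $E(u)=E(u_0;\Sigma)+\sum_jE(u_j;S^2\setminus D_j)$. So \eqref{s1} and \eqref{s2} follow by summation. With $T_0=T$ and $T_j=\tau_j^2$, the difference $\hat v_\alpha-(u_\alpha-U_\alpha)$ has
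\begin{equation}\label{moments}
L^2\text{-norm}\leqslant C(\varrho\|w_\alpha\|+T_\alpha^{1/2}),\qquad L^1\text{-norm}\leqslant C(\varrho\|w_\alpha\|+T_\alpha).
\end{equation}
Since $u_\alpha-U_\alpha$ is orthogonal to the holomorphic tangential fields, \eqref{coercive} gives \eqref{s3}.
\end{proof}

We also need a compactness statement.

\begin{lemma}\label{compact}
Let $u_n\colon S^2\to M$ be smooth non-constant weakly conformal maps of bounded energy whose tension is at most $o(1)|\nabla u_n|^2$. A subsequence converges to a bubble tree of harmonic spheres, with no loss of area and with Hausdorff convergence of the images. Suppose that the non-constant components are covers of primes with disjoint images. Let $\nu_n$ be sections of the normal bundle of these images, pulled back by $u_n$ and the nearest point projection, with $\int|\nu_n|^2=1$ in the metric $u_n^*g$. Then $\liminf\int(|\nabla^\perp\nu_n|^2-\langle V\nu_n,\nu_n\rangle)$ is at least the smallest value of $\lambda$ among the components.
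\end{lemma}

\begin{proof}
Since $|\Delta u_n|\leqslant C|\nabla u_n|^2$, the usual rescaling argument gives small energy regularity and a bubble tree. The mean curvature of $u_n$ in $\R^L$ is bounded. So the monotonicity formula and the Sobolev inequality of Michael and Simon \cite{MS} hold uniformly. All circles in a neck are short. By the isoperimetric inequality, a part of a neck between two circles therefore cannot have a fixed small area. Thus no area is lost, and the images converge by monotonicity.

We may assume that $\int|\nabla^\perp\nu_n|^2$ is bounded. Then $\int|\nu_n|^4$ is bounded, so the weak limits of $\nu_n$ on the components have total squared $L^2$-norm one. The claim follows by lower semicontinuity.
\end{proof}

\section{Unstable primes}\label{secprime}
In this section we prove Theorem \ref{gap} in case (i). Distances on $S^2$ refer to $A^*g$. Let $\ph_1,\dots,\ph_\iota$ be orthogonal eigenfields for the negative eigenvalues $\lambda_i$ of $Q$, with $Q(\ph_i)=-1$. The inverse of the Jacobi operator is $G=G_+-\sum\ph_i\otimes\ph_i$ with $G_+\geqslant0$. Its kernel is
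\[
G(z,z')=-\frac1{2\pi}\log\dist(z,z')\,\Pi+R(z,z'),
\]
where $\Pi$ is the orthogonal projection from one normal space to the other and $R\in C^{1/2}$.

Let $n$ be a large integer. For points $z_1,\dots,z_N$ at mutual distances at least $n^{-6}$, and normal vectors $f_j$ at $z_j$ with $\sum|f_j|^2=1$, put
\[
\QQ=\sum_{i\neq j}\langle f_i,G(z_i,z_j)f_j\rangle+2\sum_j\langle f_j,R(z_j,z_j)f_j\rangle,\qquad\PP=2\pi\QQ-\sum_j|f_j|^2\log|f_j|^2 .
\]
Let $p_N$ be the minimum of $\PP$.

\begin{lemma}\label{coulomb}
There is $N\in[cn,n]$ with the following properties. We have $-Cn\leqslant p_N\leqslant-cn$. Every minimizer has $|f_j|^2\geqslant c/n$ for all $j$. If two of the points have distance $n^{-6}$, then $\PP\geqslant p_N+1/n$.
\end{lemma}

\begin{proof}
Spread each $f_j$ uniformly over $\partial D(z_j,n^{-20})$ and use $G_+\geqslant0$. This gives $p_N\geqslant-CN-C\log n$ for $N\leqslant n$. Taking $n$ evenly distributed points with $f_j$ proportional to $\ph_1(z_j)$ gives $p_n\leqslant-2c_0n$ for some $c_0>0$. Let $N\leqslant n$ minimize $p_N+c_0N$. Then $p_N\leqslant-c_0n$, $N\geqslant cn$ and $p_N\leqslant p_{N-1}-c_0$.

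Suppose that $\PP(z,f)\leqslant p_N+1/n$ and that $f$ minimizes $\PP(z,\cdot)$. No $f_j$ vanishes, and the Euler--Lagrange equation is
\begin{equation}\label{EL}
\sum_{i\neq j}G(z_j,z_i)f_i+2R(z_j,z_j)f_j=-\frac{l_j}{2\pi}f_j,\qquad l_j=-\log|f_j|^2-\PP\geqslant cn .
\end{equation}
Deleting $f_j$ and normalizing gives $p_{N-1}\leqslant\PP+(2l_j+C)|f_j|^2$. Hence $|f_j|^2\geqslant c/n$.

Assume in addition that $\dist(z_1,z_2)=n^{-6}$ and $|f_1|\leqslant|f_2|$. Let $-\nu$ be the image under $G$ of the spread out vectors $f_2,\dots,f_N$. Then $|\nu|\leqslant n$. By \eqref{EL}, $\nu=l_jf_j/2\pi+O(\log n)$ on the $j$-th circle, where $l_j|f_j|\geqslant c\sqrt n$. Kato's inequality therefore shows that $\Delta|\nu|+C|\nu|$ is a positive measure with mass at least $|f_2|/2$ on the second circle. By Green's formula, the mean of $|\nu|$ over $\partial D(z_1,n^{-2})$ is at least $|\nu(z_1)|+c|f_2|\log n$.

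Only a fraction $Cn^{-3}$ of that circle lies within $n^{-6}$ of one of the $z_j$. So we can move $z_1$ to an admissible point $z'$ with $|\nu(z')|\geqslant|\nu(z_1)|+c|f_2|\log n$, and replace $f_1$ by $|f_1|\nu(z')/|\nu(z')|$. Spreading out changes the field at $z_1$ and $z'$ by $O(n^{-9})$. Hence $\PP$ decreases by at least $c|f_1||f_2|\log n-C|f_1|^2\geqslant cn^{-1}\log n$. This contradicts the definition of $p_N$.
\end{proof}

We fix this $N$, and put $T_*=\exp p_N$, $r=n^{-100}$ and $E_*=(N+1)a$.

\subsection*{The test family}
Take discs $D_j=D(z_j,\tau_j)$ whose centres are more than $n^{-6}$ apart, with $T<2T_*$. Normal vectors $f=(f_j)$ define functionals on normal fields: $-\ff_j(\nu)$ is the mean of $\langle f_j,\nu\rangle$ over $\partial D_j$, and $\ff_0=-\sum_j\ff_j$. Define matrices by
\[
\langle f,\GG f\rangle=\sum_\alpha\ff_\alpha(G\ff_\alpha),\qquad B^Tf=(\ff_\alpha(\ph_i))_{\alpha,i},\qquad\GG_+=\GG+BB^T .
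\]
Then $\|B\|^2\leqslant Cn$ and $\langle f,\GG_+f\rangle\geqslant c\sum|f_j|^2|\log\tau_j|$. For $|f|=1$, concavity of the logarithm gives
\begin{equation}\label{gibbs}
2\pi\langle f,\GG f\rangle+O(e^{-cn})=2\pi\QQ-\sum|f_j|^2\log\tau_j^2\geqslant\PP-\log T,
\end{equation}
with equality if $\tau_j^2=T|f_j|^2$.

Given $y=(y_\alpha^i)\in\R^{(N+1)\iota}$ with $|y|\leqslant T_*^{1/3}$, put $f=-\GG_+^{-1}By$ and $\nu_\alpha=\sum_iy^i_\alpha\ph_i+G_+\ff_\alpha$. The means of $\nu_0$ and $\nu_j$ over $\partial D_j$ then have the same normal component at $z_j$, and
\[
\sum Q(\nu_\alpha)=q(y):=-|y|^2+\langle By,\GG_+^{-1}By\rangle .
\]
We always have $q(y)\leqslant C|y|^2$. If $\GG\geqslant\frac12n^{-2}$, then $q(y)\leqslant-cn^{-3}|y|^2$. The equation for $f$ gives $|f_j\log\tau_j|\leqslant Cn|y|$. Hence $\nu_\alpha$ is bounded by $n^C|y|$ in $L^\infty\cap W^{1,2}$. On $D(z_j,r)$ it is a radial function plus a remainder bounded by $n^C|y|$ in $W^{1,4}$.

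Solve $\bar\partial\xi_\alpha=L\nu_\alpha$, and add holomorphic fields to the $\xi_j$ so that $\xi_j(z_j)=\xi_0(z_j)$. On the centre and on the $j$-th leaf add also the tangential field $dA(\tau_j^2/\bar\zeta_{z_j})$, cut off at radius $r$. Call the sums $v_\alpha$. The trace of $v_0-v_j$ on $\partial D_j$ has size $n^C\tau_j^{1/2}|y|$ in the scale invariant norm of $L^\infty\cap H^{1/2}$. We remove it by a correction of $v_j$ of the same size in $L^\infty\cap W^{1,2}$, supported in $D(z_j,2\tau_j)$. All these choices can be made continuously in the data and independently of the labelling.

Let $u$ be the projection to $M$ of $A+v_0$ on $\Sigma$, and of $(A+v_j)\circ\sigma_j$ on $D_j$. We use \eqref{expansion}. On each side of the $j$-th circle the missing disc contributes $-\pi\tau_j^2$, and the added tangential field contributes $-2\pi\tau_j^2+\pi\tau_j^2$. The mixed terms are $O(n^C(\tau_j^{3/2}|y|+\tau_j^{1/2}|y|^2))$. Therefore
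\begin{equation}\label{upper1}
E(u)\leqslant E_*-4\pi T+\tfrac12q(y)+e^{-cn}(T+|y|^2).
\end{equation}

We let $y$ run through a sphere whose radius is a monotone continuous function of the least eigenvalue of $\GG$. The radius is $T_*^{3/4}$ if this eigenvalue is at most $\frac12n^{-2}$, and $T_*^{1/3}$ if it is at least $n^{-2}$. The test family consists of the maps $u\circ m$ with $m\in PSL(2,\C)$, and the leaves are unordered. Its dimension is $5+3N+(N+1)\iota$.

If $\GG\geqslant n^{-2}$, then \eqref{upper1} gives $E(u)\leqslant E_*-100T_*$. Otherwise $T\geqslant(1-Cn^{-2})T_*$ by \eqref{gibbs}, and $E(u)\leqslant E_*-4\pi(1-n^{-3})T$. If in this second case two centres approach distance $n^{-6}$, then $T\geqslant(1+\frac1{2n})T_*$ by Lemma \ref{coulomb}. If $\tau_j\to0$ or $m\to\infty$, a leaf or the centre concentrates at a point, and the limit loses energy at least $a/2$. Altogether
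\begin{equation}\label{test1}
\sup_PE\leqslant E_*-T_*,\qquad\sup_{\text{ends}}E\leqslant E_*-4\pi\Big(1+\frac1{3n}\Big)T_* .
\end{equation}

\subsection*{The barrier}
Now let $(z,f)$ be a minimizer of $\PP$. Let $\Lambda=[-s_0,1]$, where $s_0$ is a large constant. For $s\in\Lambda$ we use the discs with centres $z_j$ and
\[
\tau_j^2=\exp\big(n^{-2}+\min(s,0)\big)\,T_*|f_j|^2 .
\]
We apply section \ref{secstar} with $d=1$ and write $m_0=\gamma$. Put $y^i_\alpha(u)=|\lambda_i|\int\langle u_\alpha\circ m_\alpha^{-1}-A,\ph_i\rangle$. The set $\CC$ is defined by $\dd\leqslant T_*^{1/4}$ and by the $6+3N+(N+1)\iota$ equations
\[
m_0=\Id,\quad m_j\in SO(3),\quad y_0^i=-s_+\sum_j\langle f_j,\ph_i(z_j)\rangle,\quad y^i_j=s_+\langle f_j,\ph_i(m_jz_j)\rangle ,
\]
which make up $\Theta$. On $\partial\CC$ we have $\dd=T_*^{1/4}$ or $s\in\partial\Lambda$.

Let $(u,s)\in\CC$ and $E(u)\leqslant E_*$, and use the notation of Corollary \ref{star}. If $s\leqslant0$, the $\nu_\alpha$ have no component in the negative eigenspaces, up to the errors in \eqref{moments}. So
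\begin{equation}\label{neg}
E(u)-E_*\geqslant c\,\dd^2-CT .
\end{equation}

Let $s>0$. By \eqref{gibbs} we have $\langle f,\GG f\rangle\leqslant-cn^{-2}$, so $|B^Tf|^2\geqslant cn$. The leaves contribute at most $C$ to $|B^Tf|^2$. Thus the equation for $y_0$ gives $s\leqslant C\dd$.

On $\partial D_j$ we have $w_0-w_j=A\circ m_j-A$, and the mean of $|w_\alpha|^2$ over this circle is at most $Cn\|w_\alpha\|^2$. Hence $A(m_jz_j)-A(z_j)$ is $O(\sqrt{n(\dd^2+T)})$. Since $K$ is embedded, its component normal to $K$ is $O(n(\dd^2+T))$. It follows that $e_j(U_j)=1+O(e^{-cn})$ and $|\sum\ff_\alpha(\nu_\alpha)|\leqslant n^C(\dd^2+T)$. Here, and in the next formula, the data on the $j$-th leaf are transported by $m_j$. We have
\[
Q(\nu_\alpha)=Q(\nu_\alpha-sG\ff_\alpha)+2s\,\ff_\alpha(\nu_\alpha)-s^2\,\ff_\alpha(G\ff_\alpha).
\]
The equations for $y$ say that $\nu_\alpha-sG\ff_\alpha$ has no negative component, up to the $L^1$-error in \eqref{moments} and an error $se^{-cn}$. Also $\sum\ff_\alpha(G\ff_\alpha)\leqslant-cn^{-2}$ and $\sum\|G\ff_\alpha\|_2^2\leqslant Cn$. Hence
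\[
\sum H(\hat v_\alpha)\geqslant\sum Q(\nu_\alpha)\geqslant cn^{-3}\sum\|\nu_\alpha\|_2^2-n^{-20}(\dd^2+T).
\]
Together with \eqref{s2} and \eqref{s3} this gives
\begin{equation}\label{pos}
E(u)-E_*\geqslant cn^{-3}\dd^2-4\pi(1+Cn^{-3})T .
\end{equation}
By \eqref{neg} and \eqref{pos},
\[
\inf_\CC E\geqslant E_*-4\pi(1+Cn^{-2})T_*,\qquad\inf_{\partial\CC}E\geqslant E_*-T_*/2 .
\]
In view of \eqref{test1}, condition \eqref{link} holds with $E_*-20T_*<\alpha<\beta<E_*$.

\subsection*{The intersection number}
We denote the discs of a test map $u\circ m$ by $D_i'=D(z_i',\tau_i')$ and their inversions by $\sigma_i'$. The map $u$ is uniformly within $n^CT_*^{1/3}$ of the folded map which equals $A$ outside the discs and $A\circ\sigma'_i$ on $D_i'$. On a small disc the folded map is nearly constant outside a set of small relative area, unless the disc is comparable to some $D(z_i',\tau_i'^2)$.

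Suppose that $(u\circ m,s)\in\CC$. By the last remark, each of the $N+1$ mutually distant points $m(o)$, $m\sigma_j(o)$ of $\HH^3$ is at bounded distance from one of the points $o$, $\sigma'_i(o)$. Seen from $\sigma_i'(o)$, all the other points lie within an exponentially small angle, whereas the $z_j$ are at least $n^{-6}$ apart. So $m(o)$ corresponds to $o$. After relabelling, $m$ is therefore close to $\Id$ and $\sigma_j'm\sigma_j$ is close to $SO(3)$, with errors that tend to zero as $n\to\infty$.

Consider the parameters for which these errors are below a small fixed number. There $\dd\ll T_*^{1/4}$ and
\[
m_0=m+o(1),\qquad m_j=\sigma_j'm\sigma_j+o(1),\qquad y(u\circ m)=y+O\big(n^C(|y|^2+T_*)\big).
\]
The last error is $o(|y|)$. So a linear homotopy removes the error terms without creating zeros on the boundary of this region. The resulting equations give in turn $m=\Id$, $D_j'=D_j$, and one value of $s>0$ and of $y$, because a ray meets a sphere once. This solution is non-degenerate, so the intersection number is odd. Since $T_*\to0$ as $n\to\infty$, Lemma \ref{linking} proves case (i) of Theorem \ref{gap}. \qed

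\section{Stable primes with an unstable cover}\label{seccover}
Next we prove case (ii). Put $\mu=\min_{j<d}\mu_j(A)>0$. Call $\gamma\in\Rat_d$ \emph{balanced} if the pull-back of the round area form has its centre of mass at $0\in\R^3$. If balanced maps leave every compact set, their bubble tree has at least two non-constant components, and these have degree less than $d$. By Lemma \ref{compact} the set
\[
\Omega=\{\gamma\text{ balanced}:\lambda(\gamma)\leqslant\mu/2\}
\]
is therefore compact. Let $\mathbb A$ be the group of maps $z\mapsto sz+x$ with $s>0$ and $x\in\C$. It acts simply transitively on $\HH^3$. For each $\gamma$ there is exactly one $m\in\mathbb A$ for which $\gamma\circ m$ is balanced, and this solution is non-degenerate \cite{DE}.

Fix $\gamma_0\in\Omega$ with $\lambda(\gamma_0)<0$ whose branch points are simple, and let $B\subset S^2$ be the set of these points. Fix a power of two $k>2|B|$. Fix also a Morse function $f\geqslant0$ on $S^2$ with $f^{-1}(0)=B$ which takes distinct values at its other critical points. We shall use $kN$ leaves, so that $E_*=(d+kN)a$.

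\subsection*{The test family}
Cover $S^2$ by finitely many discs $O_l$, with coordinates $z$ on $O_l$ and $x$ on $\gamma_0(O_l)$. For each $b\in B$ there is one disc $O_b$, on which $\gamma_0$ is given by $x=z^2/2$, and these discs are disjoint. The other discs stay away from $B$, and on them $x=z$. Let $\chi_l$ be a subordinate partition of unity, and let $\psi_l\in C_c^\infty(O_l)$ equal $1$ near the support of $\chi_l$.

Given distinct points $z_1,\dots,z_{kN}\notin B$ and weights $\kappa_j>0$, put
\[
\kappa=\sum_j\kappa_j,\qquad\beta_b=\sum_j\frac{\chi_b(z_j)\kappa_j}{z_j},\qquad t_b=\frac{(|\beta_b|^{3/2}-\kappa)_+}{\beta_b},
\]
with $t_b=0$ if $\beta_b=0$, and
\[
S=\kappa+\sum_b\beta_bt_b,\qquad Y=\kappa+\sum_b|\beta_b| .
\]
We require $S<S_0$, where $S_0$ is small and independent of $N$. Then $Y\leqslant CS^{2/3}$ and $|t_b|^2\leqslant Y$. Let $\tilde z_j=z_j+\psi_b(z_j)t_b$ if $z_j\in O_b$, and $\tilde z_j=z_j$ otherwise. Define a section of $\gamma_0^*T^*S^2$ by
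\[
\omega=\sum_l\omega_l,\qquad\omega_l=\psi_l(z)\sum_j\frac{\chi_l(z_j)\,\kappa_j}{x'(z_j)(z-\tilde z_j)}\,dx .
\]
We give the target sphere the metric $A^*g$, and let $\xi$ be the vector field along $\gamma_0$ dual to $\operatorname{Re}\omega$. Let $\Psi_x\colon T_xS^2\cup\{\infty\}\to S^2$ be the inverse stereographic projection from $-x$, with $d\Psi_x(0)=\Id$. Put $\Phi=\Psi_{\gamma_0}(\xi)$.

\begin{lemma}\label{gain}
If $S_0$ is small, then $E(A\circ\Phi)\leqslant E_*-3\pi S$.
\end{lemma}

\begin{proof}
Write $\frac12|\nabla\Phi|^2=|\partial\Phi|^2+|\bar\partial\Phi|^2$. If the poles of $\omega$ have total order $k'$, then $\deg\Phi=d-k'$. Hence
\begin{equation}\label{degree}
E(A\circ\Phi)=2\int|\partial\Phi|^2+(k'-d)a .
\end{equation}
The map $\Psi$ is smooth on the compactified tangent bundle, is holomorphic on the fibres, and agrees with the exponential map to first order. So, away from the poles,
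\begin{equation}\label{pointwise}
|\partial\Phi|^2\leqslant|\partial\gamma_0|^2+2\operatorname{Re}\langle\nabla_z\xi,\partial\gamma_0\rangle+C|\nabla_z\xi|^2+C\min(|\xi|,1)^2|d\gamma_0|^2,
\end{equation}
and $|\nabla_z\xi|\leqslant C|\bar\partial\omega|$. The residues of the $(1,0)$-form $\omega(\partial\gamma_0)$ add up to $\kappa+\sum\beta_bt_b=S$. By Stokes' theorem the second term on the right of \eqref{pointwise} has integral $-2\pi S$.

For the other terms we use
\begin{equation}\label{branch}
\omega_b=\frac{\psi_b(z)}{z-t_b}\Big(\beta_b+\sum_j\frac{\chi_b(z_j)\kappa_j}{z-\tilde z_j}\Big)dx .
\end{equation}
It shows that $|\bar\partial\omega|\leqslant CY$. With $W=Y+\sum\kappa_j/\dist(\cdot,\tilde z_j)$ it also shows that
\[
\min(|\xi|,1)|d\gamma_0|\leqslant C\min(W,1)+C\sum_b|t_b|\min(|\omega_b|,1).
\]
Apply Jensen's inequality, with weights $\kappa_j/\kappa$, to the convex function which is $s^2$ for $s\leqslant1$ and $2s-1$ for $s\geqslant1$. This gives $\int\min(W,1)^2\leqslant CY^2|\log Y|$. Treating the disc $|z-t_b|<\sqrt Y$ separately, we get $\int\min(|\omega_b|,1)^2\leqslant CY|\log Y|$. Altogether
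\[
\int|\partial\Phi|^2\leqslant da-2\pi S+CY^2|\log Y|\leqslant da-\tfrac32\pi S,
\]
and the lemma follows from \eqref{degree}.
\end{proof}

We now use the instability of $\gamma_0$. Choose a smooth section $\ph$ along $A\circ\gamma_0$ with $H(\ph)=-2$. Let $\chi$ be a product of logarithmic cut-off functions, one centred at each of the points $\tilde z_j$ and $b$. We choose their common profile, depending on $N$, so that $H(\chi\ph)\leqslant-1$ for all configurations. For $h>0$ let $u$ be the projection to $M$ of $A\circ\Phi+h\chi\ph$.

If $Y$ is below a threshold depending on $N$, then $\Phi$ is within $C_NY$ of $\gamma_0$ in $C^1$ on the support of $\chi$. In that case
\[
E(u)-E(A\circ\Phi)\leqslant C_NhY-h^2/4\leqslant\pi S+C_Nh^3-h^2/4 .
\]
Above the threshold the left side is at most $C_Nh$, and $S$ is bounded below. So, for all sufficiently small $h$,
\begin{equation}\label{upper2}
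E(u)\leqslant E_*-2\pi S-h^2/8 .
\end{equation}

The test family consists of the maps $u\circ m$ with $m\in\mathbb A$, subject to the following restriction:
\begin{quote}
the points $z_j$ are divided into $N$ groups of $k$ points, and $f$ is constant on each group.
\end{quote}
The division is part of the parameter. Neither the groups nor the points in a group are ordered. A group contains at most one critical point of $f$, so $P$ is a manifold of dimension $3+3kN-(k-1)N$.

\begin{lemma}\label{ends}
For small $S_0$ and $h$, all ends have energy at most $E_*-2\pi S_0$.
\end{lemma}

\begin{proof}
If $S\to S_0$, this follows from \eqref{upper2}. The maps $u$ are $L^2$-close to $A\circ\gamma_0$, so energy at least $a/2$ is lost if $m\to\infty$. In the remaining cases we claim that the poles of the limit of $\omega$ have total order less than $kN$.

Away from the limits of the points $z=t_b$, the limit of $\omega$ has only simple poles. This proves the claim if all $z_j$ stay away from $B$ while a weight tends to zero or two points collide. If some $z_j$ tends to $B$, then so does its whole group. Since $k>2|B|$, at least three points tend to the same $b$. By \eqref{branch} they leave a pole of order at most two. This proves the claim.

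The integral $\int|\partial\Phi|^2\leqslant da$ is weakly lower semicontinuous. So \eqref{degree} shows that the limit has energy at most $E_*-a+C_Nh$.
\end{proof}

\subsection*{The barrier}
Write $k=2^l$. Given unit complex numbers $\theta_v$, indexed by the $k-1$ words $v$ of length less than $l$ in the letters $\pm1$, consider the set of $k$ distinct points
\[
\Big\{\sum_{i=1}^l3^{-i}\epsilon_i\,\theta_{\epsilon_1\dots\epsilon_{i-1}}:\epsilon\in\{\pm1\}^l\Big\}\subset\C .
\]
These sets form a closed manifold $\Lambda_k$ of dimension $k-1$. Over it lies the vector bundle of rank $k-1$ whose fibre is the space of real functions on the set modulo constants. The section defined by $\operatorname{Re}z$ vanishes only if all $\theta_v=\pm\sqrt{-1}$. This is a single point of $\Lambda_k$ and a non-degenerate zero. Hence
\begin{equation}\label{euler}
\text{this bundle has odd Euler number.}
\end{equation}

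Choose $N$ points of $S^2$ which are $cN^{-1/2}$-separated and $CN^{-1/2}$-dense. The oscillation of $f$ on a disc of radius $cN^{-1/2}$ is at least $c/N$. So we can arrange that the values of $f$ at these points differ from each other, and from $0$, by at least $cN^{-2}$. At each point place a cluster from $\Lambda_k$, scaled by $N^{-3}$. This gives $kN$ points $z_j(\theta)$ for every $\theta\in\Lambda=(\Lambda_k)^N$. On different clusters $f$ has disjoint ranges.

Let $r=N^{-4}$. Given $u$ with $U_0=A\circ\gamma$, we use the discs $D(z_j(\theta),\tau)$, where $\tau$ is a continuous non-increasing function of $\lambda(\gamma)$ with
\[
\tau=N^{-20}\ \text{ if }\lambda(\gamma)\leqslant\mu/4,\qquad\tau=hN^{-20}\ \text{ if }\lambda(\gamma)\geqslant\mu/2 .
\]
The set $\CC$ is defined by $\gamma\in\Omega$, $m_j\in SO(3)$ and $\dd\leqslant\eta$. On $\partial\CC$ we have $\dd=\eta$ or $\lambda(\gamma)=\mu/2$. The section $\Theta$ consists of the centre of mass of $\gamma$ and the points $m_j^{-1}(o)$. It has rank $3+3kN$. We choose the constants in the order $S_0,\eta,N,h$.

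Let $(u,\theta)\in\CC$ and $E(u)\leqslant E_*$. By \eqref{s1} we have $E(u)\geqslant E_*-S_0$ if $\eta$ is small and $N$ is large. The leaves are strictly stable, and on $\Sigma$ the component of $w_0$ normal to $K$ is at most $C(\dist(u,K)+|w_0|^2)$. So Corollary \ref{star} gives
\begin{equation}\label{lower2}
E(u)-E_*\geqslant c\,\dd^2-CT-C\|\dist(u,K)\|_{L^2(\Sigma)}^2 ,
\end{equation}
and the last term can be omitted if $\lambda(\gamma)\geqslant\mu/4$.

If $\lambda(\gamma)\leqslant\mu/4$, let $\phi$ be the function $\dist(u,K)$ on $\Sigma$, extended harmonically to the discs. Then $\|\phi\|\leqslant C$. Since $\phi\leqslant|w_j|$ on $\partial D_j$, its mean $\phi_j$ over this circle satisfies $\phi_j^2\leqslant C\log N\,\|w_j\|^2$. On a disc $O$ of radius $CN^{-1/2}$ about $z_j(\theta)$ we have
\[
\int_O\phi^2\leqslant\frac CN\Big(\phi_j^2+\log N\int_O|\nabla\phi|^2\Big).
\]
One such disc for each cluster gives a cover of bounded multiplicity. Hence $\|\phi\|_2^2\leqslant CN^{-1}\log N$.

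For large $N$, \eqref{lower2} thus excludes $\dd=\eta$, and for $\lambda(\gamma)=\mu/2$ it gives $E(u)\geqslant E_*-h^2/16$. By \eqref{upper2} and Lemma \ref{ends}, condition \eqref{link} holds with $\alpha=E_*-2S_0$ and $\beta=E_*-h^2/12$.

\subsection*{The intersection number}
Now fix $N$, and replace $h$ and $\tau$ by $\epsilon h$ and $\epsilon\tau$, with $0<\epsilon\leqslant1$. Test maps have $\dist(u,K)\leqslant C\epsilon h$. So \eqref{upper2} and \eqref{lower2} show that they still avoid $\partial\CC$, and the ends still avoid $\CC$. The intersection number is therefore independent of $\epsilon$, and we compute it for $\epsilon\to0$.

Take a sequence of intersection points $(u\circ m,\theta)$. By \eqref{upper2} and \eqref{lower2} we have $\dd^2+S=O(\epsilon^2)$. In particular $u\to A\circ\gamma_0$ in $L^2$. By \eqref{s1}, the energy of $u\circ m$ concentrates only at the points $z_j(\theta)$, with mass $a$ at each. Since $d\geqslant2$, $m$ must stay bounded. Its limit balances $\gamma_0$, so $m\to\Id$. Hence $\lambda(\gamma)<0$, $\tau=\epsilon N^{-20}$ and $\kappa=O(\tau^2)$.

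Each leaf has a non-constant limit. So within distance $O(\tau^2)$ of each of the $kN$ points $m(z_j(\theta))$ there is a pole of $\omega$ with weight at least $c_N\tau^2$. This accounts for all poles. They stay away from $B$, so $|\beta_b|=O(\kappa)$ and all $t_b$ vanish. Since the clusters have disjoint ranges of $f$, the groups coincide with the clusters.

Write $\kappa_j=\tau^2s_j$, and let $\tau^2\bar x_j$ be the $\zeta_{z_j(\theta)}$-coordinate of $m^{-1}(z_j)$. At all intersection points $(x_j,s_j)$ lies in a fixed compact subset of $\C\times(0,\infty)$. Locally uniformly in these variables, $m_j$ converges to
\[
z\mapsto L_j\Big(\frac{1/\zeta_{z_j(\theta)}(z)-x_j}{s_j}\Big),
\]
where the M\"obius map $L_j$ depends only on $m$ and $\theta$. For this limit, $(x_j,s_j)\mapsto m_j^{-1}(o)$ is a diffeomorphism onto $\HH^3$.

We add the equations which define $P$ to the equations $\Theta=0$, and pass to the limit. The balancing condition gives $m=\Id$, and the conditions $m_j\in SO(3)$ determine $(x_j,s_j)$, both non-degenerately. The remaining equations say that $f$ is constant on each cluster. By \eqref{euler} their number of solutions is odd. Since $S_0$ is arbitrarily small, Lemma \ref{linking} completes the proof of Theorem \ref{gap}. \qed

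\section{Primes whose covers are all stable}\label{secwedge}
Here we prove Theorem \ref{wedge}. After passing to a finite cover, $\pi_1(M)$ has no element of order two. Let $K$ now be the union of the images of all primes. Each component of $K$ lifts homeomorphically to $\tilde M$. If $K$ is empty, $\tilde M$ is contractible by \cite{SU}. So we assume that $K\neq\emptyset$ and that $\tilde M$ is not a wedge of two-spheres.

Let $W\subset\tilde M$ consist of a base point and all lifts of the spherical components of $K$, joined by arcs along a tree. It is homotopy equivalent to a wedge of two-spheres. Minimal spheres generate $\pi_2(M)$ as a $\pi_1(M)$-module \cite{SU}, and those which cover a projective plane are zero in $H_2(\tilde M)$. So the pair $(\tilde M,W)$ is $2$-connected. By the theorems of Whitehead and Hurewicz there is a first $k\geqslant3$ with $\pi_k(\tilde M,W)=H_k(\tilde M,W)\neq0$. Since $\pi_k(\tilde M,W)=\pi_{k-2}(\Omega^2\tilde M,\Omega^2W)$, we obtain a smooth map
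\[
f\colon(D^{k-2},\partial D^{k-2})\times S^2\to(\tilde M,W)
\]
whose homology class is not zero.

Only finitely many arcs are involved. We may assume that they project to disjoint embedded arcs which leave $K$ along normal geodesics. Let $\Gamma\subset M$ be the union of $K$, the base point and these arcs, and let $\tilde\Gamma$ be its preimage. Since $\dim\tilde\Gamma=2$,
\begin{equation}\label{class}
[f]\neq0\quad\text{in }H_k(\tilde M,\tilde\Gamma).
\end{equation}
We regard $f_t=f(t,\cdot)$ as a map to $M$. Reparametrize it conformally for the sum of $f_t^*g$ and a small multiple of the round metric; this can be done continuously in $t$ \cite{ES}. Then $E(f_t)\leqslant E_1/2$ for a fixed number $E_1$. For $t\in\partial D^{k-2}$ the map $f_t$ has no area outside $K$, so its energy outside $K$ can be made as small as we like.

Let $r=\dist(\cdot,K)$ and $X=r\nabla r$. Write points near $K$ as $\exp\nu$, with $\nu$ normal to $K$. In a frame parallel along the normal geodesics, the Hessian of $r^2/2$ has normal block $\Id+O(r^2)$ and mixed block $O(r^2)$. Its tangential block is $O(r)$ and has trace $-\langle V\nu,\nu\rangle+O(r^3)$, because $K$ is minimal. So along any surface near $K$
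\begin{equation}\label{div}
\Div X\geqslant(1-Cr)|\nabla^\perp\nu|^2-\langle V\nu,\nu\rangle-Cr^3\geqslant-C_0r^2 .
\end{equation}
A sphere near $K$ which is minimal for a metric $\phi(r)g$ satisfies
\begin{equation}\label{first}
\int(\phi\Div X+r\phi')\,dA_g=0 .
\end{equation}
Let $\psi(r)$ be non-decreasing, equal to $C_0r^2$ for $r\leqslant\rho/2$ and constant for $r\geqslant\rho$, with $\psi'\leqslant C\rho$. Put $g_0=(1+\psi)g$.

\begin{lemma}\label{nonew}
For small $\rho$, all $g_0$-minimal spheres of energy at most $E_1$ lie in $K$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\rho\to0$. By Lemma \ref{compact} they approach $K$. By \eqref{div} and \eqref{first},
\[
(1-o(1))\int|\nabla^\perp\nu|^2-\int\langle V\nu,\nu\rangle\leqslant o(1)\int|\nu|^2 .
\]
After normalizing $\nu$ this contradicts Lemma \ref{compact}, because all $\mu_d$ are positive.
\end{proof}

Fix such a $\rho$. Let $\chi(r)$ increase from $0$ for $r\leqslant\rho/16$ to $1$ for $r\geqslant\rho/8$. For $0<s<1$ and $0\leqslant\theta\leqslant1$ put
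\[
g_1=(s+\chi)g_0,\qquad g_\theta=(1-\theta)g_0+\theta g_1 .
\]
By the monotonicity formula there is $\eta>0$, independent of $s$ and $\theta$, such that every $g_\theta$-minimal sphere of $g_1$-energy at most $2\eta$ lies in $\{r<\rho/4\}$. By \eqref{div} and \eqref{first} it then lies in $K$. We take $s<\eta/(2E_1)$. Thus:
\begin{itemize}
\item[(a)] no collection of $g_\theta$-harmonic spheres has total $g_0$-energy at most $E_1$ and total $g_1$-energy in $[\eta,2\eta]$;
\item[(b)] no collection of $g_0$-harmonic spheres has total $g_0$-energy at most $E_1$ and total $g_1$-energy at least $\eta$.
\end{itemize}

Let $q$ be a smooth map from $M$ to a Euclidean space which collapses each component of $\{r\leqslant\rho/8\}$ to a point and is otherwise injective. Scale it so that $q^*g_{\rm eucl}\leqslant g_0/2$. Its image $Z$ is a finite complex, and hence a retract of a neighbourhood, and $q(\Gamma)$ is a finite graph. With $\kappa=s/2$ define metrics
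\[
g'=\frac{g_0-\kappa g_1}{1-\kappa^2},\qquad g''=\frac{g_1-\kappa g_0}{1-\kappa^2}.
\]
Then $g''-q^*g_{\rm eucl}$ is positive definite. By Nash's theorem there is an embedding $(\iota',\iota'')$ of $M$ such that $\iota'$ is isometric for $g'$, $\iota''$ is isometric for $g''$, and the components of $q$ are among those of $\iota''$. For maps $u=(u',u'')$ into the ambient space put
\[
\mathcal E_0=\int\Big(\frac{|\nabla u'|^2+\kappa|\nabla u''|^2}2+\frac{F(u)}{\ep^2}\Big),\qquad\mathcal E_1=\int\Big(\frac{\kappa|\nabla u'|^2+|\nabla u''|^2}2+\frac{F(u)}{\ep^2}\Big).
\]
After a linear change of variables, $(1-\theta)\mathcal E_0+\theta\mathcal E_1$ is a Ginzburg--Landau energy for $g_\theta$.

We work in $\{\mathcal E_0\leqslant E_1\}$ and take $\ep$ small. By (a), Proposition \ref{identity} and the Palais--Smale condition, all convex combinations of $d\mathcal E_0$ and $d\mathcal E_1$ are bounded away from zero on $\{\eta\leqslant\mathcal E_1\leqslant2\eta\}$. So there is a direction in which both functionals decrease at a definite rate. By (b), $d\mathcal E_0$ is bounded away from zero on $\{\mathcal E_1\geqslant\eta\}$. A partition of unity now gives a bounded locally Lipschitz vector field with these properties:
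\begin{itemize}
\item it vanishes on $\{\mathcal E_1\leqslant\eta\}$ and never increases $\mathcal E_0$;
\item it does not increase $\mathcal E_1$ on $\{\mathcal E_1\leqslant2\eta\}$;
\item it decreases $\mathcal E_0$ at a definite rate on $\{\mathcal E_1\geqslant3\eta/2\}$.
\end{itemize}
Its flow takes $\{\mathcal E_0\leqslant E_1\}$ into $\{\mathcal E_1\leqslant2\eta\}$ in finite time.

For $x$ in the open unit ball $B^3$, let $m_x$ be the dilation of $S^2$ with $m_x(0)=x$ in the ball model of $\HH^3$. The family $f_t\circ m_x$ extends $L^2$-continuously to $D^{k-2}\times\overline{B^3}$, by the constant maps $f_t(x)$ for $|x|=1$. We smooth it as in \eqref{heat} and apply the flow. The members on the boundary have $\mathcal E_1<\eta$, so the flow does not move them.

Finally take the mean value over $S^2$ of the components that correspond to $q$. By the Poincar\'e inequality it lies within $C\sqrt\eta+o(1)$ of $Z$ as $\ep\to0$, where $C$ is independent of $s$. If $\eta$ was chosen small, we can retract to $Z$. This gives a continuous map $D^{k-2}\times\overline{B^3}\to Z$ which equals $q\circ f$ on $D^{k-2}\times S^2$. On $\partial D^{k-2}\times\overline{B^3}$ it is as close to $q(\Gamma)$ as we like, because there $q\circ f_t$ maps to $q(\Gamma)$ and has arbitrarily small energy.

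Lift this map to the covering space $\tilde Z$ which is obtained by collapsing the lifted tubes in $\tilde M$. It shows that $[f]$ vanishes in the homology of $\tilde Z$ relative to the preimage of $q(\Gamma)$. By excision this group is $H_k(\tilde M,\tilde\Gamma)$. This contradicts \eqref{class} and proves Theorem \ref{wedge}. \qed

\section{Generic metrics}
We use the following known facts. For a residual set of smooth metrics, a branched minimal immersion of a closed surface, orientable or not, which is not a multiple cover has no branch points (Moore \cite{Mo06}; see also \cite{W19}). For a residual set of smooth metrics, every simple minimal immersion of a closed, possibly disconnected, manifold has no Jacobi fields \cite{W17} and is self-transverse \cite[Theorem 1]{W19}. Every minimal two-sphere is a branched cover of a simple sphere or projective plane. So regular metrics are residual if $\dim M\geqslant5$.

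\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal G_p$ be the set of metrics which have at least $p$ non-degenerate embedded minimal spheres or projective planes. It is open by the implicit function theorem, and it suffices to show that it is dense.

Suppose that a non-empty open set $\mathcal U$ misses $\mathcal G_p$. Pass to a neighbourhood of a metric in $\mathcal U$ for which the number of such surfaces is maximal. Then every $g\in\mathcal U$ has exactly $l$ of them, $K_1(g),\dots,K_l(g)$, and they depend smoothly on $g$. For regular $g$ they are the images of all the primes $A_1,\dots,A_l$. Shrinking $\mathcal U$, we may assume that they are disjoint.

The numbers $\mu_d(A_i)$ depend continuously on $g$, because the quadratic forms of all branched covers are pulled back from $K_i(g)$. A conformal factor $\exp(s\dist^2(\cdot,K_i))$ near $K_i$ keeps $K_i$ minimal and adds $2s$ to all eigenvalues of all covers. So each of the conditions ``$\mu_d(A_i)\neq0$'' and ``$A_i$ has no normal Jacobi fields'' is open and dense in $\mathcal U$. Choose a regular $g\in\mathcal U$ which satisfies all of them.

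By Theorem \ref{wedge} some $\mu_d(A_i)$ is negative. Taking $d$ minimal for this $i$, we see that $A_i$ satisfies (i) or (ii) of Theorem \ref{gap}. Multiply $g$ by a function close to $1$ which is constant near each $K_j$, so that all $E(A_j)$ become rational. This keeps the metric in $\mathcal U$ and preserves (i) and (ii). All $E(A_j)$ now lie in $\delta\Z$ for some $\delta>0$.

Theorem \ref{gap} gives a compact interval $I$, disjoint from $\delta\Z$, which meets $\Sp(g')$ for all nearby metrics $g'$. For regular $g'$, however, $\Sp(g')$ consists of sums of the energies of its $l$ primes. So $\Sp(g')$ misses $I$ if $g'$ is regular and close enough. This contradiction shows that $\mathcal G_p$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The trivial subgroup has finite index in $\pi_1(M)$. The manifold $\tilde M$ is closed and has a fundamental class in a degree larger than two, so it is not a wedge of two-spheres. Hence Theorem \ref{general} applies.
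\end{proof}

\end{document}
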